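\documentclass[a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\s}{\mathbb S}
\newcommand{\E}{\mathbb E}
\newcommand{\meas}{\mathfrak m}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\RCD}{RCD}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\md}{md}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Ent}{Ent}

\title{Sphere theorems of optimal order for $\RCD$ spaces}
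\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that an $\RCD(n-1,n)$ space of radius at least $\pi-c/n$ is homeomorphic to $\s^n$, where $c>0$ is a universal constant. The order $1/n$ is optimal. The same conclusion holds if the mean distance is at least $\pi/2-c/n$, or if $\lambda_{n+1}\le n+c$. We also find the asymptotically sharp bound on the mean distance that excludes collapsing.
\end{abstract}

\maketitle

\section*{Introduction}

By the work of Colding \cite{Co} and Cheeger--Colding \cite{CC}, a closed $n$-manifold with $\Ric\ge n-1$ is diffeomorphic to $\s^n$ once its radius
\[
\rad(X)=\inf_{x\in X}\sup_{y\in X}d(x,y)
\]
is close enough to $\pi$. Petersen \cite{Pe} obtained the same conclusion when the eigenvalue $\lambda_{n+1}$ of the Laplacian is close to $n$. Honda and Mondello \cite{HM} extended the topological statements to singular spaces: there is $\epsilon_n>0$ such that an $\RCD(n-1,n)$ space with $\rad(X)\ge\pi-\epsilon_n$, or with $\lambda_{n+1}\le n+\epsilon_n$, is homeomorphic to $\s^n$. See also Kapovitch--Mondino \cite{KM}.

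Later work has improved the regularity of the homeomorphism. Honda--Peng \cite{HP} made it Lipschitz with H\"older inverse, and bi-Lipschitz charts at regular points are constructed in the preprint \cite{OAI}. The pinching constants in \cite{HM,KM,HP} come from compactness arguments in a fixed dimension, which give no information on their size. Our main result determines the order of magnitude of the best constant. Throughout, \emph{universal} means independent of the space and of the dimension.

\begin{thmA}[Radius sphere theorem of optimal order]\label{A}
There is a universal constant $c>0$ such that, for every integer $n\ge2$, every $\RCD(n-1,n)$ space $(X,d,\meas)$ with
\[
\rad(X)\ge\pi-\frac cn
\]
is homeomorphic to $\s^n$. If $(X,d)$ is a closed Riemannian manifold, it is diffeomorphic to $\s^n$.
\end{thmA}

The Einstein products $\s^p\times\s^{n-p}$ with $\Ric=n-1$ have radius at least $\pi-\pi/(2n-3)$. So the order $1/n$ cannot be improved, even for manifolds. To our knowledge the theorem is new in that case too.

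The radius can be replaced by the \emph{mean distance}
\[
\md(X)=\frac1{\meas(X)^2}\int_X\int_X d(x,y)\,d\meas(x)\,d\meas(y).
\]
It satisfies $0\le\pi/2-\md(X)\le\pi-\rad(X)$, so pinching it is a weaker assumption. Erbar--Sturm \cite{ES} showed, by compactness, that almost maximal mean distance forces $X$ to be close to a sphere. Theorem \ref{A} is a special case of the next result.

\begin{thmA}[Mean distance and eigenvalue sphere theorem]\label{B}
There are universal constants $c,C>0$ with the following property. Let $(X,d,\meas)$ be an $\RCD(n-1,n)$ space, $n\ge2$ an integer, and suppose that
\[
\mathcal D:=\min\Big\{n\Big(\frac\pi2-\md(X)\Big),\ \frac{\lambda_1+\dots+\lambda_{n+1}}{n+1}-n\Big\}\le c .
\]
Then $\meas$ is a multiple of $\cH^n$,
\[
\cH^n(X)\ge(1-C\mathcal D)\,\cH^n(\s^n),
\]
and $X$ is homeomorphic to $\s^n$. If $(X,d)$ is a closed Riemannian manifold, it is diffeomorphic to $\s^n$.
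\end{thmA}

In particular $\lambda_{n+1}\le n+c$ suffices. Both hypotheses, and the volume estimate, have the optimal dependence on $n$. We do not determine the best value of $c$ in Theorems \ref{A} and \ref{B}. The value given by the proof is computable but very small. For the step that excludes collapsing, we do obtain the asymptotically sharp constant in terms of the mean distance.

\begin{thmA}[Mean distance and essential dimension]\label{C}
Let $N\in[2,\infty)$ and let $(X,d,\meas)$ be an $\RCD(N-1,N)$ space of essential dimension $k\ge1$. Then
\[
\cos\Big(\frac\pi2\sqrt{\frac{k+1}{N+1}}\Big)\le\frac\pi2-\md(X)\le\pi-\rad(X).
\]
\end{thmA}

The left side is at least $\sin\frac{\pi(N-k)}{4(N+1)}$. This makes explicit the radius gap for non-integer $N$ found in \cite{HM}.

We now describe the proof. It uses the heat flow on the cone over $X$, and in particular the amount $\delta$ by which the Fisher information of the heat kernel falls short of its Euclidean value. Each missing dimension contributes one unit to $\delta$. There are three steps.
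\begin{enumerate}
\item A transport argument in the spirit of Otto--Villani \cite{OV} bounds an average of $\delta$ by a universal multiple of $n(\pi/2-\md(X))$.
\item A stopping time argument turns this into a lower bound on the volume.
\item Under a universal volume pinching, the harmonic functions of almost linear growth give a homeomorphism from the cone onto $\R^{n+1}$.
\end{enumerate}
The last step replaces the Reifenberg theorem, whose constants depend on $n$. As in the transformation theorem of Cheeger--Jiang--Naber \cite{CJN}, almost linear growth is propagated from scale to scale. Here this is done with respect to heat kernel measures.

On manifolds, the defect $\delta$, its evolution equations and the sub-Gaussian bound \eqref{subg} appear in Ge's work on Gromov's volume growth conjecture \cite{Ge}, which builds on Ni \cite{Ni} and Bamler \cite{Ba}. For Ricci flows, Chow--Koirala \cite{CK} compare a Fisher deficit with the Nash entropy, with constants depending on the dimension.

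Section 1 collects the facts on the heat flow that we need. Section 2 contains the proofs of the theorems, and Section 3 discusses their sharpness.

\section{Preliminary}

The letter $C$ denotes universal constants, while $c'$ and $C'$ may depend on all the data. For matrices, $|\cdot|$ is the Hilbert--Schmidt norm and $\|\cdot\|_{\tr}$ is the trace norm.

\subsection{The cone}
Let $(X,d,\meas)$ be an $\RCD(N-1,N)$ space, $N\ge2$, of essential dimension $k\ge1$ (see \cite{BS}). Put $m=N+1$. Let $Y$ be the metric cone over $X$, with vertex $o$, radial coordinate $r$ and measure $r^Ndr\otimes\meas$. Integrals over $Y$ refer to this measure unless another is indicated. By Ketterer \cite{Ke}, $Y$ is an $\RCD(0,m)$ space, and its Dirichlet form has the usual expression in polar coordinates.

Let $f_0,f_1,\dots$ be an orthogonal basis of eigenfunctions of $X$, with eigenvalues $0=\lambda_0<N\le\lambda_1\le\cdots$. They are Lipschitz. The functions
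\[
u_i=r^{\alpha_i}f_i,\qquad\alpha_i(\alpha_i+N-1)=\lambda_i,\quad\alpha_i\ge0,
\]
are harmonic on $Y$, and $\alpha_i\ge1$ for $i\ge1$.

We use the calculus of \cite{Sa,Gi2}. The tangent module of $Y$ has dimension $k+1\le m$. We fix a measurable orthonormal frame, so that tensors become matrix-valued functions. For a test function $f$ the Bochner measure decomposes as
\[
\mathbf\Gamma_2(f)=|\Hess f|^2+\Ric(f),
\]
and its total mass is $\int(\Delta f)^2$. Here $\Ric(f)$ is a nonnegative measure, quadratic in $f$, and $\Ric(F\circ f)=F'(f)^2\Ric(f)$ for smooth $F$.

If $k=N=n$, then $\meas$ is a multiple of $\cH^n$ by Honda \cite{Ho}. We call this \emph{the non-collapsed case}, normalize $\meas=\cH^n$, and define
\[
\Lambda=\log\frac{\cH^n(\s^n)}{\cH^n(X)}\in[0,\infty).
\]
Then $Y$ is non-collapsed, with asymptotic volume ratio $e^{-\Lambda}$. Hence balls in $Y$ have at most Euclidean volume, almost every point has tangent cone $(\R^m,\mathcal L^m)$, and $\tr\Hess=\Delta$; see \cite{DG,Ha}.

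\subsection{The heat flow}
Let $P_t=e^{t\Delta}$ on $Y$, let $p^x_t=p_t(x,\cdot)$ be its kernel, and let $\nu_{x,t}$ be the probability measure with density $p^x_t$. The density $p^o_t$ is a multiple of $t^{-m/2}e^{-r^2/4t}$. The estimate $|\nabla P_tg|\le P_t|\nabla g|$ of \cite{Sa} gives the local Poincar\'e and logarithmic Sobolev inequalities and their reverses \cite[Thms.~4.7.2, 5.5.2]{BGL}:
\begin{align}
2t|\nabla P_tg|^2(x)&\le\Var_{\nu_{x,t}}(g)\le2t\int|\nabla g|^2d\nu_{x,t},\label{P}\\
t\frac{|\nabla P_th|^2}{P_th}(x)&\le\Ent_{\nu_{x,t}}(h)\le t\int\frac{|\nabla h|^2}{h}\,d\nu_{x,t}.\label{LS}
\end{align}
The inequalities on the left hold for a.e.\ $x$, and those on the right for all $x$.

Call a function \emph{tame} if it is bounded by $C_\epsilon e^{\epsilon r^2}$ for every $\epsilon>0$. By \cite{JLZ}, the heat kernel has upper and lower Gaussian bounds with exponents $-d^2/((4\pm\epsilon)t)$. The upper bound also holds for $|\nabla p|$ and $|\partial_tp|$, and hence, by the semigroup law, for $|\nabla\partial_tp|$. Thus for tame $g$ and $0<s<t$ the functions $P_tg$, $\log p^x_t$ and $P_{t-s}(gp^x_s)/p^x_t$ are tame, and so are their gradients and Laplacians. By Bochner's inequality, their Hessians and the gradients of their Laplacians are square integrable against heat kernel measures. These bounds are locally uniform in time. Together with the cut-off functions of \cite{MN}, they justify the differentiations and integrations by parts below. Their constants do not enter our estimates.

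Fix a base point $x$ and write $\nu_t=\nu_{x,t}$. Norms of a function at time $t$ are taken with respect to $\nu_t$. Initial and terminal data are always tame.

A \emph{backward solution} is a family $w_s=P_{t-s}g$, $0<s\le t$. Put $V(s)=\Var_{\nu_s}(w_s)$ and $D(s)=\|\nabla w_s\|_2^2$. Then $V(0+)=0$ and
\begin{equation}\label{VD}
V'=2D,\qquad D'(s)=2\int p_s^x\,d\mathbf\Gamma_2(w_s)\ge2\|\Hess w_s\|_2^2 .
\end{equation}
The bilinear form
\[
\cN_s(f,h)=2s\int\la\nabla f,\nabla h\ra\,d\nu_s-\Cov_{\nu_s}(f,h)
\]
is positive semidefinite by \eqref{P}. We write $\cN_s(f)=\cN_s(f,f)$. Since $D$ is nondecreasing,
\begin{equation}\label{NV}
s^2\Big(\frac Vs\Big)'=\cN_s(w_s)=\int_0^s2\sigma D'(\sigma)\,d\sigma\le2sD(s)\le\frac{s}{t-s}V(t).
\end{equation}

A \emph{forward solution} is a family $\varphi_t=P_{t-s}(\varphi_sp^x_s)/p^x_t$, $t\ge s$. Its mean is constant and its supremum norm does not increase. If $w$ is a backward solution, then $\int w_t\varphi_t\,d\nu_t$ is constant. If $\varphi$ has mean zero, then
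\begin{equation}\label{FW}
\frac d{dt}\|\varphi_t\|_2^2=-2\|\nabla\varphi_t\|_2^2,\qquad
\frac d{dt}\big(t\|\varphi_t\|_2^2\big)=-\cN_t(\varphi_t)\le0 .
\end{equation}

Both parts of the next lemma are instances of Gross's hypercontractivity argument.

\begin{lemma}\label{hyper}
\begin{enumerate}
\item If $t\ge3s$, backward solutions satisfy $\|w_s\|_4\le\|w_t\|_2$ and forward solutions satisfy $\|\varphi_t\|_4\le\|\varphi_s\|_2$.
\item For all $x,y\in Y$ and $t_0>0$,
\[
\int\frac{(p^y_{4t_0})^2}{p^x_{4t_0}}\le\Big(\int\sqrt{p^x_{t_0}p^y_{t_0}}\Big)^{-2}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We may assume $w>0$. Let $q(\sigma)=1+a/\sigma$ with $a>0$. The derivative of $\|w_\sigma\|_{q(\sigma)}$ has the sign of
\[
q'q^{-2}\Ent_{\nu_\sigma}(w^q)+(q-1)\int w^{q-2}|\nabla w|^2d\nu_\sigma ,
\]
which is nonnegative by \eqref{LS}. The choice $a=t$ gives the first claim. The choice $a=s$ gives $\|w_s\|_2\le\|w_t\|_{4/3}$, and the second claim follows by duality.

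(2) Let $\ell=\log(p^y_t/p^x_t)$ and put
\[
Z=\int e^{(q-1)\ell}d\nu_{y,t},\qquad R(q,t)=\frac{\log Z}{q-1},\qquad J=\frac1Z\int|\nabla\ell|^2e^{(q-1)\ell}d\nu_{y,t}.
\]
The function $R$ extends continuously across $q=1$. The heat equation gives $\partial_tR=-qJ$. By \eqref{LS},
\[
\partial_qR=\frac{\Ent_{\nu_{y,t}}(e^{(q-1)\ell})}{(q-1)^2Z}\le tJ.
\]
So $R(t/2t_0,t)$ is nonincreasing in $t$. The claim is $R(2,4t_0)\le R(1/2,t_0)$.
\end{proof}

\subsection{Fisher defect and entropy}
For $\tau>0$ and a.e.\ $y$ define
\[
\xi(z)=\sqrt{2\tau}\,\nabla\log p^z_\tau(y),\qquad G=\int\xi\otimes\xi\,d\nu_{y,\tau},\qquad\delta(y,\tau)=m-\tr G .
\]
Then $\sqrt{2\tau}\,\nabla P_\tau g(y)=\int g\xi\,d\nu_{y,\tau}$. In particular $\xi$ has mean zero. Moreover, for a.e.\ $y$,
\begin{equation}\label{subg}
\int e^{\la a,\xi\ra}d\nu_{y,\tau}\le e^{|a|^2/2}\qquad\text{for all vectors }a .
\end{equation}
Indeed, apply \eqref{LS} to a countable dense family. For a.e.\ $y$ we get $|\int h\xi\,d\nu_{y,\tau}|^2\le2\Ent_{\nu_{y,\tau}}(h)$ for all bounded probability densities $h$. Take $h=Z^{-1}1_\Omega e^{\la a,\xi\ra}$ with $\Omega$ a ball, and let $v=\int h\xi\,d\nu_{y,\tau}$. Then $\log Z\le\la a,v\ra-|v|^2/2\le|a|^2/2$, and we let $\Omega$ exhaust $Y$.

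It follows that $0\le G\le I$. Therefore
\begin{equation}\label{rank}
N-k\le\delta\le m,\qquad|I-G|^2\le\delta .
\end{equation}

For an $\R^m$-valued backward solution $w$ we let $M_s=(\la\nabla w^i_s,\nabla w^j_s\ra)_{i,j}$, $\mathbf D(s)=\int M_s\,d\nu_s$ and $D=\tr\mathbf D$. The first part of the next lemma is a form of the Cram\'er--Rao inequality.

\begin{lemma}\label{gram}
Let $m$ be an integer, let $w$ be an $\R^m$-valued backward solution on $(0,t]$, and let $s<t$. Put $\Sigma=P_{t-s}M_t$ and $\rho_s=\tr(\Sigma-M_s)$, so that $\int\rho_s\,d\nu_s=D(t)-D(s)$.
\begin{enumerate}
\item Almost everywhere, $\delta(\cdot,t-s)\le|\sqrt{M_s}-I|^2+\rho_s$. Almost everywhere on $\{\Sigma\ge I/2\}$, also $\delta(\cdot,t-s)\le2\rho_s$.
\item $\int|\sqrt{M_s}-I|^2d\nu_s\le\|\mathbf D(s)-I\|_{\tr}+4sD'(s)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $W$ be the differential of $w_s$ at $y$, so that $M_s=WW^T$. The gradient estimate gives $\Sigma\ge M_s$.

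(1) Put $\tau=t-s$ and $\zeta=(w_t-w_s(y))/\sqrt{2\tau}$. Under $\nu_{y,\tau}$, the mean of $\zeta\otimes\xi$ is $W$, and $\zeta$ is centered with covariance at most $\Sigma$ by \eqref{P}. For any linear map $O$, expanding $\int|\xi-O\zeta|^2d\nu_{y,\tau}\ge0$ gives
\[
\tr G\ge2\tr(OW)-\tr(O\Sigma O^T).
\]
Taking $O$ from the polar decomposition of $W$ gives $\tr G\ge2\tr\sqrt{M_s}-\tr\Sigma$, which is the first bound. Taking $O=W^T\Sigma^{-1}$ gives $\delta\le\tr(\Sigma^{-1}(\Sigma-M_s))$, which implies the second.

(2) Let $h=\Hess w_s(e,\cdot)$ for a unit vector $e$. Use singular bases of $W$, with singular values $\sigma_i$, padding with zeros if $k+1<m$. The derivative of $\sqrt{M_s+\epsilon I}$ in the direction $e$ has entries
\[
\frac{\sigma_jh_{ij}+\sigma_ih_{ji}}{\sqrt{\sigma_i^2+\epsilon}+\sqrt{\sigma_j^2+\epsilon}} .
\]
Hence $|\nabla\sqrt{M_s+\epsilon I}|^2\le2|\Hess w_s|^2$. Let $B=\int\sqrt{M_s}\,d\nu_s$. Using \eqref{P} and \eqref{VD}, and letting $\epsilon\to0$, we get
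\[
v:=\int|\sqrt{M_s}-B|^2d\nu_s\le2sD'(s).
\]
The matrix $\mathbf D(s)-B^2$ is nonnegative and has trace $v$. Thus
\[
|B-I|^2\le\|B^2-I\|_{\tr}\le\|\mathbf D(s)-I\|_{\tr}+v.
\]
The integral in (2) equals $v+|B-I|^2$.
\end{proof}

For the rest of this section we are in the non-collapsed case. For a probability density $f$ let $H(f)=-\int f\log f$, and put
\[
\Phi(y,t)=\frac m2\log(4\pi et)-H(p^y_t),\qquad A^y_t=\Hess\log p^y_t+\frac I{2t}.
\]
Since $(\partial_t-\Delta)(-p\log p)=|\nabla p|^2/p$, we have $(\partial_t-\Delta)\Phi=\delta/2t$. That is, for $s<t$,
\begin{equation}\label{duh}
\Phi(x,t)=\int\Phi(\cdot,t-s)\,d\nu_{x,s}+\int_0^s\int\frac{\delta(\cdot,t-\sigma)}{2(t-\sigma)}\,d\nu_{x,\sigma}\,d\sigma .
\end{equation}
We also use the sharp logarithmic Sobolev inequality of Balogh--Krist\'aly--Tripaldi \cite[Thm.~1.1]{BKT}. On $Y$ it says that every probability density $f$ with $\sqrt f\in H^{1,2}$ satisfies
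\begin{equation}\label{stam}
e^{2H(f)/m}\int\frac{|\nabla f|^2}f\ge2\pi em\,e^{-2\Lambda/m}.
\end{equation}

\begin{lemma}\label{entropy}
Let $x,y\in Y$.
\begin{enumerate}
\item Let $h(t)=H(\frac12(p^x_t+p^y_t))-\frac m2\log(4\pi et)+\Lambda$. Then $t(e^{2h(t)/m}-1)$ is nondecreasing.
\item We have $0\le\Phi\le\Lambda$ and $\Phi(o,t)=\Lambda$. Moreover $\Phi(\cdot,t)\to0$ a.e.\ as $t\to0$.
\item The function $\Phi(x,t)$ is nondecreasing in $t$, and $\int_0^\infty t\int|A^x_t|^2d\nu_{x,t}\,dt\le\Lambda/2$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Along the heat flow $H'=\int|\nabla f|^2/f$. So \eqref{stam} says that $(te^{2h/m})'\ge1$.

(2) The function in (1) is at least $-t$, so by monotonicity it is nonnegative. For $y=x$ this reads $\Phi\le\Lambda$. Next, $q=(4\pi t)^{-m/2}e^{-d(x,\cdot)^2/4t}$ has integral at most $1$ by the Bishop inequality. Hence $H(p^x_t)\le-\int\log q\,d\nu_{x,t}$. The Laplacian comparison theorem \cite{Gi1} gives $\int d(x,\cdot)^2d\nu_{x,t}\le2mt$, and so $\Phi\ge0$. The value at $o$ follows from the formula for $p^o_t$. At a point with Euclidean tangent cone the rescaled heat kernels converge to the Euclidean one \cite{AHT}. The Gaussian bounds then give $\Phi\to0$.

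(3) This is Ni's entropy formula \cite{Ni}. Let $J=\|\nabla\log p^x_t\|_2^2=-\int\Delta\log p^x_t\,d\nu_t$. Then $\partial_t\Phi=m/2t-J$, and Bochner's inequality gives
\[
-J'\ge2\|\Hess\log p^x_t\|_2^2=2\|A^x_t\|_2^2+\frac{2J}t-\frac m{2t^2}.
\]
Therefore $(t\Phi)''\ge2t\|A^x_t\|_2^2$. The convex function $t\Phi$ lies between $0$ and $\Lambda t$, so its slope stays in $[0,\Lambda]$. Both claims follow.
\end{proof}

\section{Proof of main results}

The hypotheses of the theorems enter only through the quantities
\[
\bar\delta(s)=\int\delta(\cdot,1-s)\,d\nu_{o,s},\qquad\eta=\int_0^1\bar\delta(s)\,ds .
\]

\subsection{Bounds on the Fisher defect}

\begin{proposition}\label{dist}
Let $\kappa$ be the mean of $\cos d$ over $X\times X$. Then
\[
0\le\kappa\le\frac\pi2-\md(X)\le\pi-\rad(X)
\]
and
\begin{equation}\label{arc}
\arccos\kappa\le\int_0^{\pi/2}\sqrt{1-\bar\delta(\sin^2\theta)/m}\ d\theta .
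\end{equation}
In particular $\eta\le\pi m\,(\pi/2-\md(X))$.
\end{proposition}

\begin{proof}
By the Bishop--Gromov inequality, the distribution of $d(x,\cdot)$ on $X$ is stochastically dominated by the probability measure proportional to $\sin^{N-1}t\,dt$ on $[0,\pi]$. Testing with the nondecreasing functions $-\cos t$ and $t+\cos t$ gives $\kappa\ge0$ and $\md(X)+\kappa\le\pi/2$. Testing with $t$ shows that every distance function has mean at most $\pi/2$. Each $x$ has a partner $x'$ with $d(x,\cdot)+d(x',\cdot)\ge\rad(X)$. Hence $\md(X)\ge\rad(X)-\pi/2$.

For $y=(r,x)$ and $z=(r',x')$ in $Y$ let $b(y,z)=rr'\cos d(x,x')$. Gradients are taken in $y$. We have $|\nabla b|\le r(z)$ and $\la\nabla b,r\nabla r\ra=b$. For $0<s<1$, let $\E$ denote integration against $p_s(o,y)p_{1-s}(y,z)$. Then $\E\,r(y)^2=2ms$ and $\E\,r(z)^2=2m$. Put
\[
a(s)=\frac{\E b}{2m\sqrt s}\in(-1,1).
\]
As $s\to1$ we have $a(s)\to1$. Dilating $y$ by $s^{-1/2}$ shows that
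\[
\lim_{s\to0}a(s)=\frac\kappa{2m}\Big(\int r\,d\nu_{o,1}\Big)^2\le\kappa .
\]

Let $S=\nabla\log p^z_{1-s}(y)$. Since $\nabla\log p^o_s=-r\nabla r/2s$, the heat equation and an integration by parts give
\[
\frac d{ds}\E b=\E\la\nabla b,S\ra+\frac{\E b}{2s},\qquad\text{that is,}\qquad2m\sqrt s\,a'=\E\la\nabla b,S\ra .
\]
For fixed $y$ the vector $S$ has mean zero. So we may replace $\nabla b$ by $\nabla b-as^{-1/2}r\nabla r$ in the last expression. Now
\[
\E|\nabla b-as^{-1/2}r\nabla r|^2\le2m(1-a^2),\qquad\E|S|^2=\frac{m-\bar\delta(s)}{2(1-s)} .
\]
The Cauchy--Schwarz inequality gives
\[
(\arcsin a)'\le\frac{\sqrt{1-\bar\delta(s)/m}}{2\sqrt{s(1-s)}} .
\]
Integrating with $s=\sin^2\theta$ proves \eqref{arc}. Finally, $\sqrt{1-v}\le1-v/2$ and $ds\le d\theta$. So \eqref{arc} implies $\eta\le2m\arcsin\kappa\le\pi m\kappa$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
By \eqref{rank}, $1-\bar\delta/m\le(k+1)/(N+1)$. Now apply Proposition \ref{dist}.
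\end{proof}

From now on $N=n$ is an integer.

\begin{proposition}\label{eig}
If $\epsilon:=\frac1{n+1}(\lambda_1+\dots+\lambda_{n+1})-n\le\frac12$, then $\eta\le6\epsilon$.
\end{proposition}

\begin{proof}
Since $\lambda_i-n=(\alpha_i-1)(\alpha_i+n)$, we have $\sum_{i=1}^m(\alpha_i-1)\le\epsilon$. Take $o$ as base point and fix $s\in(0,1)$. The map $w=(u_1,\dots,u_m)$ is a backward solution that does not depend on time. By separation of variables, the $f_i$ can be normalized so that $\mathbf D(\sigma)$ is diagonal with entries $(\sigma/s)^{\alpha_i-1}$. Lemma \ref{gram} with $t=1$ gives
\[
\bar\delta(s)\le4sD'(s)+D(1)-D(s)\le4\epsilon+\sum_{i=1}^m(s^{1-\alpha_i}-1)\le4\epsilon+s^{-\epsilon}-1 .
\]
Hence $\eta\le4\epsilon+\epsilon/(1-\epsilon)\le6\epsilon$.
\end{proof}

\subsection{From the Fisher defect to the volume}

\begin{proposition}\label{vol}
There is a universal $\eta_0>0$ such that if $\eta\le\eta_0$, then we are in the non-collapsed case and $\Lambda\le C\eta$.
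\end{proposition}

\begin{proof}
If $\eta<1$, then $k=n$ by \eqref{rank}. So $\Lambda$ is defined and finite.

\emph{Step 1: a good base point.} The functions $\delta$ and $\Phi$ are invariant under parabolic dilations of the cone. Thus
\[
\int_0^1\int\delta(\cdot,4)\,d\nu_{o,s}\,ds=\int_0^1\bar\delta\Big(\frac s{s+4}\Big)ds\le\frac{25}4\eta .
\]
For $s\le1$, formula \eqref{duh} and $\Phi(o,1)=\Lambda$ give
\[
\int(\Lambda-\Phi(\cdot,1))\,d\nu_{o,s}=\int_0^{s/(s+1)}\frac{\bar\delta(\sigma)}{2(1-\sigma)}\,d\sigma\le\eta .
\]
Both integrands on the left are nonnegative. So there is a set of positive measure of points $x$ with
\begin{equation}\label{good}
\delta(x,4)\le8\eta,\qquad\Phi(x,1)\ge\Lambda-8\eta .
\end{equation}
Let $\xi$ and $G$ be associated with $(x,4)$. For a.e.\ $x$ the function $\xi$ is tame and centered, $G\le I$, and
\begin{equation}\label{rp}
\Var_{\nu_{x,s}}(P_{4-s}g)\ge\frac s4\Big|\int g\xi\,d\nu_{x,4}\Big|^2\qquad\text{for all tame $g$ and all }s\in(0,4].
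\end{equation}
To see \eqref{rp}, apply the first inequality of \eqref{P} to $P_{4-s}g$, for rational $s$ and for $g$ in a countable dense family. Both sides are continuous in $s$ and in $g\in L^2(\nu_{x,4})$. We fix a base point $x$ with all these properties.

\emph{Step 2: an almost isometric map.} Consider the $\R^m$-valued backward solution $w_s=\sqrt8\,P_{4-s}\xi$. By \eqref{rp} its covariance matrix at time $s$ is at least $2sG^2$. So $\mathbf D(s)\ge G^2$ by \eqref{P}. At time $4$ the covariance matrix is $8G$, so \eqref{VD} gives
\[
\int_0^4\big(D(s)-\tr G^2\big)\,ds=4\tr(G-G^2)\le4\delta(x,4).
\]
The integrand is nonnegative and nondecreasing, and $\tr(I-G^2)\le2\delta(x,4)$. Hence
\[
D(2)-D(0+)\le C\eta,\qquad\|\mathbf D(s)-I\|_{\tr}\le C\eta\quad\text{for }s\le2 .
\]
By the weak type maximal inequality there is $t\in[1,2]$ such that
\begin{equation}\label{maxi}
D(t)-D(s)\le C\eta\,(t-s)\qquad\text{for all }0<s<t .
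\end{equation}
In particular $D'(t)\le C\eta$. Put $\beta=2|\sqrt{M_t}-I|$. Then $M_t\ge(1-\beta)I$, and Lemma \ref{gram}(2) gives $\int\beta\,d\nu_t\le C\sqrt\eta$.

\emph{Step 3: stopping.} Let $(B_s)$ be the diffusion on $Y$ generated by $\Delta$ and started at $x$. The process $(P_{t-s}\beta)(B_s)$, $s<t$, is a continuous nonnegative martingale. Let $T$ be the first time at which it is at least $1/2$, with $T=t$ if there is none. Then $\mathbb P(T<t)\le C\sqrt\eta$. Before time $T$ we have $(P_{t-s}M_t)(B_s)\ge I/2$. So by Lemma \ref{gram}(1), almost surely $\delta(B_s,t-s)\le2\rho_s(B_s)$ for a.e.\ $s<T$.

By \eqref{duh} and the Markov property,
\[
\Phi(B_s,t-s)+\int_0^s\frac{\delta(B_\sigma,t-\sigma)}{2(t-\sigma)}\,d\sigma
\]
is a continuous martingale on $[0,t)$. Stop it at $\min(T,s)$ and use $0\le\Phi\le\Lambda$. This gives
\[
\Phi(x,t)\le\Lambda\,\mathbb P(T<t)+\int\Phi(\cdot,t-s)\,d\nu_s+\int_0^t\frac{D(t)-D(\sigma)}{t-\sigma}\,d\sigma .
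\]
The middle term tends to $0$ as $s\to t$, by Lemma \ref{entropy}(2). The last term is at most $C\eta$ by \eqref{maxi}. With \eqref{good} and Lemma \ref{entropy}(3) we obtain
\[
\Lambda-8\eta\le\Phi(x,t)\le C\sqrt\eta\,\Lambda+C\eta .
\]
If $\eta_0$ is small, the term $C\sqrt\eta\,\Lambda$ can be absorbed on the left.
\end{proof}

\subsection{From the volume to the topology}
In this subsection we are in the non-collapsed case, and the base point $x\in Y$ is arbitrary. The first lemma says that backward solutions become almost linear at small times, at a universal rate.

\begin{lemma}\label{linear}
If $\sqrt\Lambda\le s/t\le1/6$, then every backward solution on $(0,t]$ satisfies
\[
\cN_s(w_s)\le C(s/t)^{3/2}\,V(t).
\]
\end{lemma}

\begin{proof}
By scaling we take $t=1$. We first prove that
\begin{equation}\label{bdd}
\cN_s(P_{1-s}g)\le C(s^2+\Lambda)\qquad\text{if }|g|\le1\text{ and }s\le\tfrac12 .
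\end{equation}
By \eqref{NV} we may assume that $g$ is continuous with compact support. Let $w_s=P_{1-s}g$ and $\tau=1-s$, and set
\begin{align*}
e(s)&=\int\delta(\cdot,\tau)\,d\nu_s,\\
E(s)&=\int\Big(\int p^x_s\,p^z_\tau\,|A^z_\tau|^2+\int p^x_s\,p^z_\tau\,d\Ric(\log p^z_\tau)\Big)dz .
\end{align*}

\emph{Step 1: $e$ and $E$ are small on average.} By \eqref{duh} and Lemma \ref{entropy}(2), $\int_0^1e\le2\Lambda$. Consider
\[
j(s)=\frac{m-e(s)}{2\tau}=\int\int\frac{|\nabla p^z_\tau|^2}{p^z_\tau}\,d\nu_s\,dz .
\]
For $h=p^z_\tau$ we have $(\partial_s+\Delta)(|\nabla h|^2/h)=2h\,\mathbf\Gamma_2(\log h)$. Also $\int\int p^z_\tau\,\Delta\log p^z_\tau\,d\nu_s\,dz=-j$. Expanding $|A^z_\tau|^2$ therefore gives $E=j'/2-j/\tau+m/4\tau^2$, that is,
\[
4\tau^2E=-(\tau e)' .
\]
Multiply by $s$ and integrate by parts. Since $0\le e\le m$, we get $\int_0^{1/2}sE(s)\,ds\le2\Lambda$.

\emph{Step 2: the Hessian.} For a.e.\ $y$,
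\[
\Hess w_s(y)=\int g(z)\Big(A^z_\tau(y)+\frac{\xi(z)\otimes\xi(z)-I}{2\tau}\Big)d\nu_{y,\tau}(z).
\]
Let $B\ge0$ be a symmetric matrix with $|B|\le1/2$, and let $Q=\la B\xi,\xi\ra-\tr B$. As in \cite{HKZ}, average \eqref{subg} over a centered Gaussian vector $a$ with covariance $B$. This gives
\[
\int e^{Q/2}d\nu_{y,\tau}\le e^{-\tr B/2}\det(I-B)^{-1/2}\le e^{|B|^2/2}.
\]
So the mean of $Q_+$ is at most $C$. The mean of $-Q$ is $\tr(B(I-G))\le\sqrt\delta$, by \eqref{rank}. Hence the mean of $|Q|$ is at most $C(1+\sqrt\delta)$. Splitting into positive and negative parts extends this bound to all symmetric $B$ with $|B|\le1$. By duality,
\[
|\Hess w_s|^2(y)\le2\int|A^z_\tau(y)|^2\,d\nu_{y,\tau}(z)+C(1+\delta(y,\tau)).
\]

\emph{Step 3: the Ricci term.} For a Riemann sum $\sum a_ig(z_i)p^{z_i}_\tau$ of $w_s$, with $a_i\ge0$, the Cauchy--Schwarz inequality gives
\[
\Ric\Big(\sum a_ig(z_i)p^{z_i}_\tau\Big)\le\Big(\sum a_ip^{z_i}_\tau\Big)\sum a_i\frac{\Ric(p^{z_i}_\tau)}{p^{z_i}_\tau}.
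\]
The map $z\mapsto p^z_\tau$ is continuous in the graph norm of $\Delta$, and $\Ric$ is continuous from this norm to total variation. Passing to the limit,
\[
\Ric(w_s)\le\int p^z_\tau\Ric(\log p^z_\tau)\,dz .
\]

By \eqref{VD} and Steps 2 and 3, $D'\le C(1+e+E)$ on $(0,1/2]$. Now \eqref{bdd} follows from \eqref{NV} and Step 1.

\emph{Step 4: truncation.} Let $w$ be any backward solution with mean zero and $V(1)=1$. By Lemma \ref{hyper}, $\|w_{1/3}\|_4\le1$. So for $L>0$ we can write $w_{1/3}=g_1+g_2$ with $|g_1|\le L$ and $\|g_2\|_2\le1/L$. Apply the rescaled estimate \eqref{bdd} to $g_1$, and \eqref{NV} to $g_2$. For $s\le1/6$ this gives
\[
\cN_s(w_s)\le CL^2(s^2+\Lambda)+Cs/L^2 .
\]
Take $L^2=s^{-1/2}$.
\end{proof}

\begin{proposition}[Three-scale inequalities]\label{three}
There are universal constants $K\ge24$ and $\Lambda_0>0$ such that the following holds if $\Lambda\le\Lambda_0$.
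\begin{enumerate}
\item For a backward solution on $(0,t]$, the function $U(s)=V(s)/s$ satisfies
\[
U(t/K)-U(t/K^2)\le U(t)/240 .
\]
\item For a forward solution on $[t,\infty)$ with mean zero, the function $F(s)=s\|\varphi_s\|_2^2$ satisfies
\[
F(Kt)-F(K^2t)\le F(t)/240 .
\]
\end{enumerate}
\end{proposition}

\begin{proof}
We take $t=1$ and require $\Lambda_0\le K^{-4}$. By \eqref{NV} and Lemma \ref{linear}, the left side of (1) is at most $CK^{-1/2}U(1)$. So (1) holds for all large $K$.

For (2), normalize $F(1)=1$. Then $\|\varphi_3\|_4\le1$ by Lemma \ref{hyper}. Truncate $\varphi_3$ at $\pm L$, subtract the mean, and let $\psi$ be the forward solution with this datum at time $3$. Then $|\psi|\le2L$, $\|\psi_3\|_2\le\|\varphi_3\|_2$ and $\|\varphi_3-\psi_3\|_2\le1/L$. By \eqref{FW}, for $\sigma\ge3$,
\begin{equation}\label{trunc}
\sigma\|\psi_\sigma\|_2^2\le1,\qquad\big|F(\sigma)-\sigma\|\psi_\sigma\|_2^2\big|\le\frac4L,\qquad\int_3^\infty\|\nabla\psi_s\|_2^2\,ds\le1 .
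\end{equation}
In particular we can fix $s\in[3,4]$ with $\cN_s(\psi_s)\le8$.

Let $T\in[K,K^2]$ and $w_\sigma=P_{T-\sigma}\psi_T$. Write $\ell=\log p^x_\sigma$ and $\mathcal L=\Delta+\la\nabla\ell,\nabla\cdot\ra$. The operator $\mathcal L$ is symmetric in $L^2(\nu_\sigma)$, and
\[
\partial_\sigma w=-\mathcal Lw+\la\nabla\ell,\nabla w\ra,\quad
\partial_\sigma\psi=\mathcal L\psi+\la\nabla\ell,\nabla\psi\ra,\quad
\partial_\sigma p^x=\operatorname{div}(p^x\nabla\ell).
\]
In the derivative of $\int\la\nabla w,\nabla\psi\ra\,d\nu_\sigma$ the two terms containing $\mathcal L$ cancel. What remains is the integral of
\[
\la\nabla\la\nabla\ell,\nabla w\ra,\nabla\psi\ra+\la\nabla w,\nabla\la\nabla\ell,\nabla\psi\ra\ra-\la\nabla\ell,\nabla\la\nabla w,\nabla\psi\ra\ra,
\]
which is $2\Hess\ell(\nabla w,\nabla\psi)$. The covariance of $w$ and $\psi$ is constant, so
\[
\frac d{d\sigma}\cN_\sigma(w_\sigma,\psi_\sigma)=4\sigma\int A^x_\sigma(\nabla w_\sigma,\nabla\psi_\sigma)\,d\nu_\sigma .
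\]

By \eqref{P}, $|\nabla w_\sigma|\le2L(T-\sigma)^{-1/2}$. By Lemma \ref{linear} and \eqref{trunc}, $\cN_s(w_s)\le CT^{-5/2}$. Integrate from $s$ to $T$ and use the Cauchy--Schwarz inequality for $\cN_s$:
\[
\cN_T(\psi_T)\le CT^{-5/4}+CL\int_s^T\frac{\sigma\,\|A^x_\sigma\|_2\,\|\nabla\psi_\sigma\|_2}{\sqrt{T-\sigma}}\,d\sigma .
\]
By Lemma \ref{entropy}(3) and \eqref{trunc},
\[
\int_s^{K^2}\sigma\|A^x_\sigma\|_2\|\nabla\psi_\sigma\|_2\,d\sigma\le K\sqrt\Lambda.
\]
Now integrate over $T\in[K,K^2]$, and use \eqref{FW} and \eqref{trunc}:
\[
F(K)-F(K^2)\le\frac8L+CK^{-1/4}+CLK^2\sqrt\Lambda .
\]
We choose $L$ and $K$ large, and then $\Lambda_0$ small.
\end{proof}

\begin{theorem}\label{top}
There is a universal $\Lambda_1>0$ such that $X$ is homeomorphic to $\s^n$ if $\Lambda\le\Lambda_1$. If in addition $X$ is a closed Riemannian manifold, it is diffeomorphic to $\s^n$.
\end{theorem}

\begin{proof}
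Let $\Lambda_1=\min\{\Lambda_0,1/(320K)\}$ and $\gamma=\log2/\log K\le1/4$. Let $l$ be the number of indices $i\ge1$ with $\alpha_i\le1+\gamma$. We show that
\[
u=(u_1,\dots,u_l):Y\to\R^l
\]
is a homeomorphism.

\emph{Step 1: distinct heat kernels merge slowly.} Let $x\ne y$, take $x$ as base point, and consider the forward solution $\varphi_t=p^y_t/p^x_t-1$. Put $F(t)=t\|\varphi_t\|_2^2$. The integral $\int|p^x_t-p^y_t|$ is continuous in $t$. It tends to $2$ as $t\to0$, and to $0$ as $t\to\infty$ by \eqref{P}. Choose $t_0$ at which it equals $1$, and put $t_j=4K^{j-1}t_0$ for $j\ge1$.

Since $\int\sqrt{p^x_{t_0}p^y_{t_0}}\ge\int\min(p^x_{t_0},p^y_{t_0})=1/2$, Lemma \ref{hyper}(2) gives $F(t_1)\le12t_0$.

To bound $F(t_2)$ from below, let $\bar p=\frac12(p^x_t+p^y_t)$ and
\[
J(t)=H(\bar p)-\tfrac12H(p^x_t)-\tfrac12H(p^y_t)=\frac12\int p^x_t\log\frac{p^x_t}{\bar p}+\frac12\int p^y_t\log\frac{p^y_t}{\bar p}.
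\]
Then $J\le\log2$, and $J(t_0)\ge1/8$ by Pinsker's inequality. The last expression can only increase if $\bar p$ is replaced by another probability density. Replacing it by $p^x_t$ gives $J\le\frac12\|\varphi_t\|_2^2$.

The function $h$ of Lemma \ref{entropy}(1) satisfies $J\le h\le J+\Lambda\le1$. Since $v\le e^v-1\le2v$ on $[0,1]$, that lemma gives $th(t)\ge t_0/16$ for $t\ge t_0$. Hence $F(t)\ge t_0/8-2\Lambda t$, and so
\[
F(t_2)\ge t_0/10\ge F(t_1)/120 .
\]

By Proposition \ref{three}(2) and induction, $F(t_{j+1})\ge F(t_j)/2$ for all $j\ge2$. Thus $\|\varphi_{t_j}\|_2^2\ge c't_j^{-1-\gamma}$. By Lemma \ref{hyper}(1) we also have
\[
\|\varphi_{t_{j+1}}\|_4^2\le\|\varphi_{t_j}\|_2^2\le2K\|\varphi_{t_{j+1}}\|_2^2 .
\]
H\"older's inequality $\|\cdot\|_2^3\le\|\cdot\|_1\|\cdot\|_4^2$ now yields
\begin{equation}\label{slow}
\Big(\int|p^x_{t_j}-p^y_{t_j}|\Big)^2\ge c'\,t_j^{-1-\gamma}\qquad(j\ge3).
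\end{equation}

\emph{Step 2: $u$ is injective.} For $i,j\ge0$ consider the finite sum
\[
h_{ij,t}=\sum_{q\ge0}\frac{(-t)^q}{q!}\Delta^q(r^{2j}u_i).
\]
It satisfies $P_th_{ij,t}=r^{2j}u_i$. It is a constant multiple of $t^ju_i$ times the Laguerre polynomial $L_j^{(\alpha_i+m/2-1)}(r^2/4t)$. So these functions form an orthogonal basis of $L^2(\nu_{o,t})$, with squared norms $c_{ij}t^{\alpha_i+2j}$. Parseval's identity for the tame function $(p^x_t-p^y_t)/p^o_t$ gives
\[
\Big(\int|p^x_t-p^y_t|\Big)^2\le\int\frac{(p^x_t-p^y_t)^2}{p^o_t}=\sum_{i,j}\frac{\big((r^{2j}u_i)(x)-(r^{2j}u_i)(y)\big)^2}{c_{ij}\,t^{\alpha_i+2j}}<\infty .
\]
If $u(x)=u(y)$, all terms with $\alpha_i+2j\le1+\gamma$ vanish. The sum is then $o(t^{-1-\gamma})$ as $t\to\infty$, which contradicts \eqref{slow}.

Thus $u$ is injective. In particular it vanishes only at $o$, so by homogeneity it is proper.

\emph{Step 3: non-degeneracy.} Let $w$ be a nonconstant affine function of $u$, and let $x$ be any base point. We claim that
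\begin{equation}\label{nondeg}
V(t)=\Var_{\nu_{x,t}}(w)\ge c't^{1+\gamma}\qquad\text{for all small }t .
\end{equation}
The function $U(t)=V(t)/t$ is positive and nondecreasing, and it is $O(t^\gamma)$ as $t\to\infty$. Since $K^\gamma=2$, there is $t$ with $U(t)\le4U(t/K)$. By Proposition \ref{three}(1) and induction, $U(t/K^{j+1})\ge U(t/K^j)/2$ for all $j\ge1$. This proves \eqref{nondeg}.

\emph{Step 4: $u$ is surjective.} The image of $u$ is closed. Suppose that it omits a point $a\in\R^l$, and let $u(x)$ be a point of the image nearest to $a$. Then
\[
w:=2\la u-u(x),a-u(x)\ra\le|u-u(x)|^2\quad\text{on }Y.
\]
The function $w$ is nonconstant and has mean zero under $\nu_{x,t}$. The map $u$ is locally Lipschitz with polynomial growth. So for small $t$ we have $\|w\|_1=2\|w_+\|_1\le C't$ and $\|w\|_4^2\le C't$. By H\"older's inequality $V(t)\le C't^{4/3}$. This contradicts \eqref{nondeg}, because $\gamma\le1/4$.

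\emph{Step 5: conclusion.} The map $u$ is a proper continuous bijection, hence a homeomorphism. It sends the rays of $Y$ onto the curves $r\mapsto(r^{\alpha_i}a_i)_i$ with $a\ne0$. Each such curve crosses the unit sphere exactly once, and transversally. So $u$ induces a homeomorphism $X\to\s^{l-1}$. A non-collapsed $\RCD(n-1,n)$ space has a nonempty open subset that is a topological $n$-manifold \cite{KM}. Therefore $l=n+1$.

Suppose that $X$ is a closed Riemannian manifold. Then $u$ is smooth away from $o$. If $du$ were singular at some $x\ne o$, a nonconstant linear function $w$ of $u$ would have $\nabla w(x)=0$. This gives $V(t)=O(t^2)$, contradicting \eqref{nondeg}. So $u$ is a diffeomorphism away from $o$, and the induced map $X\to\s^n$ is a diffeomorphism.
\end{proof}

\begin{proof}[Proof of Theorems \ref{A} and \ref{B}]
Suppose $\mathcal D\le c\le1/2$. Since $\pi(n+1)\le6n$, Propositions \ref{dist} and \ref{eig} give $\eta\le6\mathcal D$. If $c$ is small, Proposition \ref{vol} shows that $\meas$ is a multiple of $\cH^n$ and that $\Lambda\le C\mathcal D$. The volume estimate follows from $e^{-\Lambda}\ge1-\Lambda$. After decreasing $c$ once more, Theorem \ref{top} applies. This proves Theorem \ref{B}. Theorem \ref{A} follows, because $\mathcal D\le n(\pi-\rad(X))$ by Proposition \ref{dist}.
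\end{proof}

\section{Sharpness of the results}

Let $p,q\ge2$ and $p+q=n$. The product of the round spheres $\s^p$ and $\s^q$ of radii $\sqrt{(p-1)/(n-1)}$ and $\sqrt{(q-1)/(n-1)}$ has $\Ric=n-1$ and is not a sphere. Its radius is
\[
\pi\sqrt{\frac{n-2}{n-1}}\ge\pi-\frac\pi{2n-3}.
\]
For every $n\ge3$ the round $(n-1)$-sphere with $\Ric=n-1$ has the same radius, and it is also an $\RCD(n-1,n)$ space. Together with Theorem \ref{A}, this shows that the best constant $\epsilon_n$ in the radius theorem of \cite{HM} satisfies
\[
\frac cn\le\epsilon_n\le\frac\pi{2n-3}\qquad(n\ge3).
\]
Since $\pi/2-\md\le\pi-\rad$, the same examples show that the order $1/n$ is optimal for the mean distance.

For $p=\lfloor n/2\rfloor$ the product has
\[
\lambda_{n+1}\le\frac{p(n-1)}{p-1}=n+1+O(1/n).
\]
So the constant in the eigenvalue hypothesis cannot be replaced by an unbounded function of $n$.

The round $n$-sphere of radius $1-\epsilon/n$, with $0<\epsilon<1$, has $\mathcal D$ and $1-\cH^n(X)/\cH^n(\s^n)$ both comparable to $\epsilon$, uniformly in $n$. So the volume estimate of Theorem \ref{B} is optimal up to the value of $C$.

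Finally, the round $(n-1)$-sphere with $\Ric=n-1$ has mean distance $\frac\pi2\sqrt{(n-2)/(n-1)}$. Compare this with Theorem \ref{C} for $k\le n-1$. It follows that the supremum of $\md(X)$ over all $\RCD(n-1,n)$ spaces of essential dimension less than $n$ is
\[
\frac\pi2-\frac\pi{4n}+O\Big(\frac1{n^2}\Big).
\]

\end{document}
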